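\documentclass[12pt,fleqn]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\A}{{\cal A}}
\newcommand{\G}{{\cal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\norm}[2][]{\left\|#2\right\|_{#1}}
\newcommand{\set}[1]{\left\{#1\right\}}
\DeclareMathOperator{\divg}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Infinitely many solutions of the Brezis--Nirenberg problem for the $p$-Laplacian in low dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the Dirichlet problem for $-\Delta_p u=\lambda|u|^{p-2}u+|u|^{p^*-2}u$ has infinitely many sign-changing solutions in every smooth bounded domain of $\R^N$, for every $\lambda$ above the first eigenvalue, when $p^2<N<p^2+p$. This range lies below the threshold $N>p^2+p$ of Cao, Peng, and Yan. No symmetry of the domain is assumed, and $\lambda$ may be an eigenvalue. In particular, a nontrivial solution exists at every higher eigenvalue as soon as $N>p^2$. The solutions consist of a large number of positive bubbles on a small negative background. The proof uses no finite dimensional reduction. It rests on an energy identity that is uniform in the number of bubbles, and on a linking argument in which the bubbles are added one at a time.
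\end{abstract}

{\small \tableofcontents}

\section{Introduction}

This paper concerns the number of solutions of the critical growth problem
\begin{equation} \label{101}
\left\{\begin{aligned}
- \Delta_p u & = \lambda\, |u|^{p-2}\, u + |u|^{p^* - 2}\, u && \text{in } \Omega\\
u & = 0 && \text{on } \partial\Omega,
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^N$ is a bounded domain with smooth boundary, $1<p<N$, $p^*=Np/(N-p)$, and $\lambda>0$ is fixed. The solutions are the critical points of
\[
E(u)=\int_\Omega\left(\frac1p\,|\nabla u|^p-\frac\lambda p\,|u|^p-\frac1{p^*}\,|u|^{p^*}\right)dx,\quad u\in W=W^{1,p}_0(\Omega).
\]
This functional satisfies the Palais--Smale condition below the level $c^*=S^{N/p}/N$, where $S$ is the best Sobolev constant. We write $\lambda_1$ for the first Dirichlet eigenvalue of $-\Delta_p$ in $\Omega$.

Let $N\ge p^2$. There is a positive solution for $\lambda<\lambda_1$ by Brezis and Nirenberg \cite{BN}, Garc\'ia Azorero and Peral Alonso \cite{GP}, and Guedda and V\'eron \cite{GV}. Degiovanni and Lancelotti \cite{DL}, extending Capozzi et al.\ \cite{CFP}, found a nontrivial solution for each $\lambda>\lambda_1$ that is not an eigenvalue. At eigenvalues they need the stronger condition
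\begin{equation} \label{102}
\frac{N^3+p^3}{N^2+N}>p^2.
\end{equation}
Finitely many solutions for $\lambda$ slightly below an eigenvalue were obtained by Cerami et al.\ \cite{CFS} for $p=2$, by Perera et al.\ \cite{PSY} for general $p$, and by Marinho and Perera \cite{MP} for anisotropic systems. All of these solutions lie below the compactness threshold.

Infinitely many solutions for a fixed $\lambda$ were obtained by Devillanova and Solimini \cite{DS} for $p=2$ and $N\ge7$, and by Cao, Peng, and Yan \cite{CPY} for $N>p^2+p$. The compactness theorems behind these results do not extend to lower dimensions. There, infinite multiplicity has been proved for $p=2$ in symmetric domains, e.g., by Fortunato and Jannelli \cite{FJ} and Sun et al.\ \cite{SWY}; see He et al.\ \cite{HLWW} for a recent account of the semilinear case. For $p\ne2$ and $N\le p^2+p$ we know of no such result in general domains.

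The role of the dimension comes from scaling. Let
\[
\sigma=\frac{N-p}{p},\qquad \beta=\frac{N-p}{p-1}.
\]
A bubble of width $\mu$ interacts with a bounded background at order $\mu^\sigma$, with the term $\lambda|u|^p$ at order $\mu^p$, and with the boundary or another bubble at order $\mu^\beta$. The condition of \cite{CPY} is $p<\sigma$. We treat the range
\begin{equation} \label{103}
\sigma<p<\beta,\quad\text{that is,}\quad p^2<N<p^2+p.
\end{equation}
In this range
\[
q:=\frac{p}{p-\sigma}>p,\qquad p^*-1>p.
\]

Our construction is suggested by the following heuristic. Put $k$ positive bubbles on a small negative background $-v$. Up to constants, the bubble at $x_i$ contributes $c^*+v(x_i)\,\mu_i^\sigma-\lambda\mu_i^p$ to the energy. Maximizing over widths and positions leaves
\[
kc^*+\frac1p\int_\Omega\big(|\nabla v|^p-\lambda v^p\big)\,dx+k\norm[\infty]{v}^q.
\]
If $\lambda>\lambda_1$, this has a minimum below $kc^*$, at an amplitude of order $k^{-1/(q-p)}$.

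The degeneracy of $\Delta_p$ stands in the way of the usual Lyapunov--Schmidt reduction, and we argue differently. We modify the functional so that only positive bubbles can form, and we find a critical point of the modified functional by a linking argument. An energy identity that holds uniformly in the number of bubbles (Theorem \ref{T31}) then shows that the modification is inactive at this point.

Several ideas come from earlier work. For $p=2$ and $\lambda$ close to an eigenvalue, solutions with a fixed number of bubbles on a small background of the opposite sign were built by Iacopetti and Vaira \cite{IV} and Li et al.\ \cite{LVWW}. Wei and Yan \cite{WY} used the number of bubbles as the large parameter, and Cerami et al.\ \cite{CPS} and Ao and Wei \cite{AW} maximized over the positions of many bumps in the absence of symmetry. Induction on the number of bubbles, with mod $2$ topology of symmetric products, goes back to Bahri and Coron \cite{BC}. The choice of peaks and the use of the Pohozaev identity in Section \ref{S31} follow Schoen's method, as presented in \cite{He,LZ}.

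\subsection{The case $p^2<N<p^2+p$}

\begin{theorem} \label{T11}
Assume that $p^2<N<p^2+p$ and $\lambda>\lambda_1$. Then problem \eqref{101} has a sequence of sign-changing solutions whose energies tend to infinity. More precisely, there is a constant $C>1$ such that for every sufficiently small $\eps>0$, there are a solution $u$ and an integer $n$ with
\[
\frac1C\le n\,\eps^{q-p}\le C,\qquad \frac{\eps^p}{C}\le nc^*-E(u)\le C\eps^p,\qquad \norm[p]{u}+\norm[\infty]{u^-}\le C\eps.
\]
\end{theorem}

\begin{remark}
The cases $N\le p^2$, $N=p^2+p$, and $\lambda\le\lambda_1$ are not covered by our argument.
\end{remark}

\subsection{The case $N>p^2$}

Together with \cite{CPY} and \cite{DL}, Theorem \ref{T11} has the following consequences.

\begin{corollary} \label{C13}
If $N>p^2$ and $N\ne p^2+p$, then problem \eqref{101} has infinitely many solutions for every $\lambda>\lambda_1$.
\end{corollary}

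\begin{corollary} \label{C14}
If $N>p^2$, then problem \eqref{101} has a nontrivial solution for every $\lambda>\lambda_1$.
\end{corollary}

\begin{remark}
Thus at all the higher eigenvalues, condition \eqref{102} can be replaced by $N>p^2$.
\end{remark}

\subsection{A related system}

When the two exponents agree and the coupling is symmetric, the system of \cite{MP} in the regime $\gamma=1$ reads
\begin{equation} \label{104}
\left\{\begin{aligned}
- \Delta_p u & = \tfrac\lambda2\, |u|^{p/2-2}\, |v|^{p/2}\, u + |u|^{p^* - 2}\, u && \text{in } \Omega\\
- \Delta_p v & = \tfrac\lambda2\, |u|^{p/2}\, |v|^{p/2-2}\, v + |v|^{p^* - 2}\, v && \text{in } \Omega\\
u = v & = 0 && \text{on } \partial\Omega,
\end{aligned}\right.
\end{equation}
with $p>2$. Its first eigenvalue is $2\lambda_1$.

\begin{corollary} \label{C16}
If $N>p^2$ and $N\ne p^2+p$, then system \eqref{104} has infinitely many solutions with both components nonzero for every $\lambda>2\lambda_1$.
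\end{corollary}

\section{The limit problem}

From now on \eqref{103} holds and $\lambda>\lambda_1$. We write $p'=p/(p-1)$, $\A(\xi)=|\xi|^{p-2}\xi$, $u\vee v=\max\set{u,v}$, $u\wedge v=\min\set{u,v}$, and $u^\pm=(\pm u)\vee0$. The distance to $\partial\Omega$ is $d(x)$, and $\zeta\in W$ is the solution of $-\Delta_p\zeta=1$, so that $\zeta\in C^1(\overline\Omega)$ and $0<\zeta\le Cd$. We use the comparison principle, the Harnack inequality, local bounds for subsolutions, and $C^{1,\alpha}$ estimates up to the boundary without further mention (see \cite{GV,HKM,Li,Se}).

Let $U(y)=U(0)\,(1+|y|^{p'})^{-\sigma}$, with $U(0)$ chosen so that
\begin{equation} \label{201}
-\Delta_pU=U^{p^*-1}\quad\text{in }\R^N,
\end{equation}
and let $U_{x,\mu}=\mu^{-\sigma}U((\cdot-x)/\mu)$. Then $\int|\nabla U|^p=\int U^{p^*}=m_0:=S^{N/p}$. The function $U$ decays like $|y|^{-\beta}$, and it belongs to $L^p$ because $N>p^2$.

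\begin{proposition} \label{P21}
Every positive weak solution of \eqref{201} in $W^{1,p}_{\rm loc}(\R^N)$ is one of the functions $U_{x,\mu}$.
\end{proposition}

This is due to \cite{CGS} for $p=2$ and to \cite{DMMS,Sc,Ve} for solutions of finite energy. We need the statement without any energy assumption, which is the Euclidean case of Theorem 1.1 of the recent preprint \cite{Rig}.

Let $L\phi=-\divg\,(D\A(\nabla U)\nabla\phi)-(p^*-1)\,U^{p^*-2}\phi$. Let $X$ be the completion, in the norm $(\int|\nabla U|^{p-2}|\nabla\phi|^2)^{1/2}$, of the space of $C^1_c$ functions that are constant near the origin.

\begin{proposition}[see \cite{FN,FZ,PV}] \label{P22}
The weak solutions of $L\phi=0$ in $X$ are the linear combinations of $\partial_1U,\dots,\partial_NU$ and $\sigma U+y\cdot\nabla U$.
\end{proposition}

Put $V=U/(1+|y|^{p'})$. Then $\sigma U+y\cdot\nabla U=-(\beta/p)(U-pV)$ and $LU=-(p^*-p)\,U^{p^*-1}$, so
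\begin{equation} \label{202}
LV=-\frac{p^*}{N}\,U^{p^*-1}.
\end{equation}

Let $E_0(u)=\int_\Omega\big(\frac1p|\nabla u|^p-\frac1{p^*}(u^+)^{p^*}\big)$. The negative parts of a Palais--Smale sequence of $E_0$ tend to zero in $W$. So the global compactness theorem of Mercuri and Willem \cite[Theorem 1.2]{MW} and Proposition \ref{P21} give the following.

\begin{proposition} \label{P23}
If $v_m\rightharpoonup0$ in $W$, $E_0'(v_m)\to0$, and $E_0(v_m)\to c$, then $c/c^*$ is a nonnegative integer.
\end{proposition}

Finally we recall the Pohozaev identity in the form proved in \cite{DMS}. Let $D$ be a smooth bounded domain with outer normal $\mathbf n$, and let $u\in C^1(\overline D)$ solve $-\Delta_pu=f(u)$, where $f$ is continuous. Put $F(t)=\int_0^tf$. Then for every $C^1$ vector field $\mathbf X$,
\begin{multline} \label{203}
\int_D\Big[\A(\nabla u)\cdot D\mathbf X\,\nabla u+\Big(F(u)-\frac1p|\nabla u|^p\Big)\divg\mathbf X\Big]\\
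=\int_{\partial D}\Big[(\A(\nabla u)\cdot\mathbf n)(\mathbf X\cdot\nabla u)+\Big(F(u)-\frac1p|\nabla u|^p\Big)\,\mathbf X\cdot\mathbf n\Big].
\end{multline}

\section{An energy identity for solutions with many bubbles}

In this section $H>0$ is small, $e\in C(\R)$, and $u\in W$ satisfies
\begin{equation} \label{301}
-\Delta_pu=f(u):=(u^+)^{p^*-1}+\lambda(u^+)^{p-1}-e(u),\qquad 0\le e\le H^{p-1},\qquad \norm[1]{u^+}\le H.
\end{equation}
No bound on the energy of $u$ is assumed. Constants depend only on $N$, $p$, $\lambda$, and $\Omega$, and limits as $H\to0$ are uniform in $u$ and $e$. Note that $u\in C^1(\overline\Omega)$ and $u\ge-H\zeta\ge-CHd$.

\begin{theorem} \label{T31}
For small $H$ there are $n\ge0$ disjoint balls $B_i=B_{r_i}(x_i)\subset\Omega$, bubbles $U_i=U_{x_i,\mu_i}$, and a function $\overline u\in W$ with the following properties.
\begin{enumerate}
\item[(i)] $\max r_i\to0$ and $\max\mu_i/r_i\to0$ as $H\to0$. Moreover, $0<u\le2U_i$ in $B_i$, and $|\nabla u|\le CU_i/(\mu_i+|x-x_i|)$ in the concentric ball $\frac34B_i$.
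\item[(ii)] $\overline u=u$ outside $\bigcup\frac12B_i$, and in each $B_i$ the function $\overline u$ is the minimum of $u$ and a positive constant. Moreover, $-\Delta_p\overline u\ge-H^{p-1}$ and $\norm[p]{\nabla\overline u}\le CH$.
\item[(iii)] $\sum_{d(x_i)<\rho}\mu_i^p\le C\rho H^p$ for every $\rho>0$. In particular, $\sum\mu_i^p\le CH^p$.
\item[(iv)] For each $\rho>0$, if $H$ is small enough and $d(x_i)\ge\rho$, then
\[
\mu_i^{p-\sigma}\le C\,\Big(\sup_{B_\rho(x_i)}u^-+\rho H\Big).
\]
\item[(v)] With $c_1=\lambda\int_{\R^N}U^{p-1}V>0$,
\[
\frac1N\int_\Omega(u^+)^{p^*}=nc^*-c_1\sum_{i=1}^n\mu_i^p+o(H^p).
\]
\end{enumerate}
\end{theorem}

The proof takes the rest of the section. We will often use the following lower bound. Let $B_\rho(x)\subset\Omega$, $0<r<\rho$, and $T,\kappa\ge0$. If $u\ge T$ on $\partial B_r(x)$ and $u\ge-\kappa$ on $\partial B_\rho(x)$, then for each $\gamma\in(0,1)$,
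\begin{equation} \label{302}
u(y)\ge\gamma\, Tr^\beta\big(|y-x|^{-\beta}-\rho^{-\beta}\big)-\kappa-C_\gamma H\rho,\qquad r\le|y-x|\le\rho.
\end{equation}
To see this, compare $u$ with the radial function $\psi$ defined by $\psi(\rho)=-\kappa$ and
\[
-|\psi'|^{p-2}\psi'(t)=(\beta Tr^\beta)^{p-1}\,t^{1-N}-H^{p-1}t/N.
\]
It satisfies $-\Delta_p\psi=-H^{p-1}$, $\psi(r)\le T$, and $-\psi'(t)\ge\gamma\beta Tr^\beta t^{-\beta-1}-C_\gamma H$.

\subsection{Peaks} \label{S31}

Where $u(x)>0$, define $\mu(x)$ by $u(x)=U(0)\,\mu(x)^{-\sigma}$. Call $x$ a \emph{peak} if $\mu(x)\le d(x)$ and $u\le u(x)$ in $B_{\mu(x)}(x)$. Choose a maximal family of peaks $x_1,\dots,x_n$ with $|x_i-x_j|\ge\mu_i\vee\mu_j$ for $i\ne j$, where $\mu_i=\mu(x_i)$. It is finite because $u$ is bounded. Two peaks that violate this separation condition have the same height, so every peak $x$ is within distance $\mu(x)$ of some $x_i$. Let $D(x)$ be the distance from $x$ to $\set{x_1,\dots,x_n}\cup\partial\Omega$, and let $d_i$ be the distance from $x_i$ to $\set{x_j:j\ne i}\cup\partial\Omega$.

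\begin{lemma} \label{L32}
For small $H$ we have $\mu_i^{N-\sigma}\le CH$ and $u\le CD^{-\sigma}$.
\end{lemma}

\begin{proof}
The gradient estimate gives $u\ge u(x_i)/2$ in $B_{c\mu_i}(x_i)$, so the first claim follows from $\norm[1]{u^+}\le H$. Suppose that the second fails along a sequence with $H\to0$. Let $x$ maximize $D^\sigma u$ and let $\mu=\mu(x)$, so that $D(x)/\mu\to\infty$. A subsequence of the functions $\mu^\sigma u(x+\mu\,\cdot)$ converges in $C^1_{\rm loc}$ to a nonnegative solution of \eqref{201} with maximum $U(0)$ at the origin. This solution is $U$ by Proposition \ref{P21}. Hence there is a peak of width $(1+o(1))\mu$ at distance $o(\mu)$ from $x$. Then $D(x)\le2\mu$, a contradiction.
\end{proof}

Fix a small $\delta>0$, depending only on $N$ and $p$. Write $U_i(r)$ for the value of $U_i=U_{x_i,\mu_i}$ on $\partial B_r(x_i)$. Let $r_i$ be the largest $r\le d_i/4$ such that
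\[
|u-U_i|\le\delta\, U_i\ \text{ in }B_r(x_i),\qquad Hr\le U_i(r).
\]
Put $B_i=B_{r_i}(x_i)$, $T_i=U_i(r_i)$, and $\theta_i=T_i^p\,r_i^{N-p}$. The balls $B_i$ are disjoint. The gradient estimate gives $r_i\ge c\mu_i$ and the bound for $|\nabla u|$ in Theorem \ref{T31} (i). In particular,
\begin{equation} \label{303}
T_i\asymp\mu_i^{\beta-\sigma}r_i^{-\beta},\qquad \theta_i\asymp(\mu_i/r_i)^\beta\asymp T_i\,\mu_i^\sigma.
\end{equation}

For a ball $B$ of radius $\rho$, let
\[
{\cal P}(u,B)=\int_{\partial B}\Big[(\A(\nabla u)\cdot\mathbf n)(\rho\,\partial_{\mathbf n}u+\sigma u)-\frac\rho p\,|\nabla u|^p\Big].
\]
By \eqref{203} and the equation tested with $u$, this equals $\int_B(NF(u)-\sigma uf(u))-\rho\int_{\partial B}F(u)$. Since $NF(t)-\sigma tf(t)\ge\frac\lambda2t^p-CH^p$ for $t\ge0$,
\begin{equation} \label{304}
\frac\lambda2\int_{\frac12B_i}u^p\le{\cal P}(u,\tfrac12B_i)+Cr_i^N\big(H^p+T_i^p+T_i^{p^*}\big).
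\end{equation}
The right-hand side is at most $C\theta_i$. Therefore
\begin{equation} \label{305}
\mu_i^p\le C\theta_i,\qquad \mu_i^{p-\sigma}\le CT_i,\qquad r_i^\beta\le C\mu_i^{\beta-p}\to0.
\end{equation}

The next lemma rules out clusters and towers of bubbles inside $\set{u>0}$.

\begin{lemma} \label{L33}
There is a constant $L_0$ such that, for small $H$, no index $i$ satisfies
\begin{equation} \label{306}
B_{L_0r_i}(x_i)\subset\set{u>0}\quad\text{and}\quad L_0Hr_i\le T_i.
\end{equation}
\end{lemma}

\begin{proof}
Otherwise \eqref{306} holds along a sequence with $L_0\to\infty$ and $H\to0$. Among the indices that satisfy it, take $i$ with the smallest $r_i$. Write $r=r_i\to0$ and $T=T_i$, and set $z(y)=u(x_i+ry)/T$. We pass to subsequences freely. By \eqref{302}, $z\ge c_\rho>0$ on each fixed ball $B_\rho$.

Let $x_j\in B_{\rho r}(x_i)$ with $j\ne i$. Then $r_j\le\rho r/4$, so $T_j\ge c_\rho T$. If $r_j/r\to0$, then $j$ also satisfies \eqref{306}, contrary to the choice of $i$. So $r_j\asymp r$. It follows that the points $(x_j-x_i)/r$ converge locally to a discrete set $Z$ with $Z\cap B_4=\set0$. By Lemma \ref{L32} and the Harnack inequality, $z$ is locally bounded in $\R^N\setminus Z$. Hence $T_j\asymp T$, and $\mu_j\asymp\mu_i$ by \eqref{303}.

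Suppose that $r/\mu_i$ stays bounded. Then $\mu_i^\sigma u(x_i+\mu_i\,\cdot)$ is locally bounded in all of $\R^N$, and by Proposition \ref{P21} it converges to $U$ in $C^1_{\rm loc}$. Since $U$ has only one critical point, $Z=\set0$. So $2r$ meets the conditions that define $r_i$, which is absurd.

Thus $r/\mu_i\to\infty$. Again $\mu_i^\sigma u(x_i+\mu_i\,\cdot)\to U$, while $z$ converges in $C^1_{\rm loc}(\R^N\setminus Z)$ to a $p$-harmonic function $z_\infty$. Let $\Gamma(y)=|y|^{-\beta}$ and $\phi=z_\infty-\Gamma$. Apply \eqref{302} between the radii $\rho\mu_i$ and $\rho r$, pass to the limit, and then let $\rho\to\infty$ and $\gamma\to1$. This gives $\phi\ge0$. Also $\phi\le\delta\Gamma$ in $B_1\setminus\set0$.

We have $\phi\not\equiv0$. Indeed, if $r<d_i/4$, then $\phi=\delta$ at some point of $\partial B_1$. If $r=d_i/4$, then some $x_j$ lies at distance $4r$ from $x_i$, and $z_\infty$ is unbounded near the corresponding point of $Z$. Since $\nabla\Gamma\ne0$, the function $\phi$ solves a linear uniformly elliptic equation near each of its zeros. By the strong maximum principle, $\phi>0$ in $\R^N\setminus Z$.

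For small $\delta$, interior estimates give $|\nabla\phi|\le|\nabla\Gamma|/2$ in $\set{1/4<|y|<3/4}$. In this annulus $\phi$ solves a linear equation in divergence form whose ellipticity and H\"older constants depend only on $N$ and $p$. So with $b=\min_{\partial B_{1/2}}\phi\in(0,C\delta]$,
\[
\phi+|\nabla\phi|\le Cb\quad\text{on }\partial B_{1/2},
\]
where $C$ is independent of $\delta$.

Dominated convergence and \eqref{306} give $\int_{\frac12B_i}f(u)=(1+o(1))\int_{\frac12B_i}U_i^{p^*-1}$. Hence $\A(\nabla z_\infty)$ and $\A(\nabla\Gamma)$ have the same flux through $\partial B_{1/2}$, and Taylor's formula gives $\int_{\partial B_{1/2}}\partial_{\mathbf n}\phi=O(b^2)$. Since ${\cal P}(\Gamma,B_{1/2})=0$, a second use of Taylor's formula gives
\[
{\cal P}(z_\infty,B_{1/2})=-\sigma\int_{\partial B_{1/2}}|\nabla\Gamma|^{p-1}\phi+O(b^2)<0
\]
if $\delta$ is small. But dividing \eqref{304} by $\theta_i$ and passing to the limit gives ${\cal P}(z_\infty,B_{1/2})\ge0$.
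\end{proof}

As a consequence,
\begin{equation} \label{307}
T_i\le C\,\Big(\sup_{B_\rho(x_i)}u^-+H\rho+U_i(\rho)\Big)\qquad\text{for }0<\rho\le d(x_i).
\end{equation}
Indeed, if this failed with a large $C$, then $r_i/\rho$ would be small and \eqref{302} would give \eqref{306}. Since $U_i(\rho)\le C\mu_i^{\beta-\sigma}\rho^{-\beta}$ and $\beta>p$, part (iv) of Theorem \ref{T31} follows from \eqref{305} and \eqref{307}.

\subsection{Estimates away from the peaks}

Let $\Omega'=\Omega\setminus\bigcup\frac12B_i$ and $\mathfrak e=|\nabla u|^p+|u|^p+(u^+)^{p^*}$.

\begin{lemma} \label{L34}
For small $H$ and all $\rho>0$, we have $\int_{\Omega'\cap\set{d<\rho}}\mathfrak e\le C\rho H^p$.
\end{lemma}

\begin{proof}
Set $\Theta(x)=H+d(x)^{-1}\inf_{B_{d(x)/2}(x)}u^+$.

\emph{Step 1.} Let $y\in\Omega'$ satisfy $u(y)\ge C_1Hd(y)$, where $C_1$ is a large constant. By Lemma \ref{L32} and the Harnack inequality for $u+CHd(y)$, we have $u\ge cu(y)$ in $B_{D(y)/2}(y)$. We claim that $D(y)\ge cd(y)$. We may assume that $D(y)=|y-x_i|\le d(y)/10$ for some $i$. Then $r_i\le2D(y)$. By \eqref{302}, $u\ge cu(y)$ in $B_{3D(y)}(y)$, so $T_i\ge cu(y)$. If $C_1$ is large, \eqref{307} with $\rho=d(x_i)$ now gives $T_i\le CU_i(d(x_i))$. Hence $r_i\ge cd(x_i)$, which proves the claim.

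For such $y$ it follows that $u(y)^{p^*}\le C(u(y)/d(y))^p$. It also follows, by \eqref{302}, that $u\ge cu(y)-CHd(y)$ in $B_{3d(y)/4}(y)$. So for every $x\in\Omega$,
\[
|u|<T:=Cd(x)\,\Theta(x),\qquad (u^+)^{p^*}\le C\,\Theta(x)^p\qquad\text{in }\Omega'\cap B_{d(x)/8}(x).
\]
Test $-\Delta_pu\ge-H^{p-1}$ with $\xi^p(T-u)^+$, where $\xi$ is a cutoff function supported in $B_{d(x)/4}(x)$ and equal to $1$ in $B_{d(x)/8}(x)$. This gives $\int_{\set{u<T}}\xi^p|\nabla u|^p\le Cd(x)^N\Theta(x)^p$. Thus the integral of $\mathfrak e$ over $\Omega'\cap B_{d(x)/8}(x)$ is at most $Cd(x)^N\Theta(x)^p$. Multiplying by $d(x)^{-N}$ and integrating in $x$ gives
\begin{equation} \label{308}
\int_{\Omega'\cap\set{d<\rho}}\mathfrak e\le C\int_{\set{d<2\rho}}\Theta^p.
\end{equation}

\emph{Step 2.} Let $x$ be near $\partial\Omega$ and let $\pi(x)=x+d(x)\,\mathbf n$ be the nearest boundary point. We claim that
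\begin{equation} \label{309}
\Theta(x)\le C\big(H+|\nabla u(\pi(x))|\big).
\end{equation}
We may assume that $\kappa=H/(\Theta(x)-H)$ is small. Let $z(y)=u(x+d(x)y)/\inf_{B_{d(x)/2}(x)}u$. Then $z\ge1$ in $B_{1/2}$ and $-\Delta_pz\ge-C\kappa^{p-1}$ in $B_1$. Since $u\ge-CHd$ and $\partial\Omega$ is smooth, $z\ge-C\kappa(1-y\cdot\mathbf n)$ in $B_1$. The function $|y|^{-\beta-1}$ is strictly $p$-subharmonic and has no critical points. So for small $\kappa$, comparison gives
\[
z\ge2^{-\beta-1}(|y|^{-\beta-1}-1)-C\kappa(1-y\cdot\mathbf n)\quad\text{in }B_1\setminus B_{1/2}.
\]
Both sides vanish at $y=\mathbf n$. Hence $|\nabla z(\mathbf n)|\ge c$, which is \eqref{309}.

\emph{Step 3.} Let $\mathbf X_0$ be a smooth extension of the outer normal of $\Omega$. Put $\mathbf X=\mathbf X_0+\sum\xi_i\,(\mathbf X_0(x_i)-\mathbf X_0)$, where $\xi_i\in C_c^\infty(B_i)$ is a cutoff function equal to $1$ in $\frac12B_i$ with $|\nabla\xi_i|\le C/r_i$. Then $|D\mathbf X|\le C$, and $D\mathbf X=0$ outside $\Omega'$. By \eqref{203} and \eqref{308},
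\[
{\cal B}:=\int_{\partial\Omega}|\nabla u|^p\le C\int_{\Omega'}(\mathfrak e+H^p)\le C\int_\Omega\Theta^p.
\]
By \eqref{309}, $\int_{\set{d<\rho}}\Theta^p\le C\rho\,(H^p+{\cal B})$ for small $\rho$. Also $\Theta\le CHd^{-N-1}$, since $\norm[1]{u^+}\le H$. So ${\cal B}\le C\rho{\cal B}+C_\rho H^p$, and a small fixed $\rho$ gives ${\cal B}\le CH^p$. The lemma now follows from \eqref{308}.
\end{proof}

We have $\theta_i\le C\int_{B_i\setminus\frac12B_i}\mathfrak e$. If $r_i\ge\mu_i$, this holds because $u$ drops by at least $cT_i$ across the annulus, $\delta$ being small. If $r_i<\mu_i$, it holds because of the term $(u^+)^{p^*}$. Hence
\begin{equation} \label{310}
\sum_{d(x_i)<\rho}\theta_i\le C\rho H^p.
\end{equation}
With \eqref{303} and \eqref{305} this proves parts (i) and (iii) of Theorem \ref{T31}.

Define $\overline u=u\wedge2U_i(r_i/2)$ in $B_i$ and $\overline u=u$ elsewhere. Locally it is a minimum of supersolutions, so $-\Delta_p\overline u\ge-H^{p-1}$. The gradient bound in (i) gives $\int_{\frac12B_i}|\nabla\overline u|^p\le C\theta_i$. So (ii) follows from Lemma \ref{L34} and \eqref{310}.

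\subsection{The energy of one bubble}

By (ii) and the Sobolev inequality, the integral of $(u^+)^{p^*}$ over $\Omega\setminus\bigcup B_i$ is $O(H^{p^*})$. In view of \eqref{310}, the following lemma therefore gives (v) and completes the proof of Theorem \ref{T31}.

\begin{lemma}
As $H\to0$, we have $\frac1N\int_{B_i}u^{p^*}=c^*-c_1\mu_i^p+o(\theta_i)$ uniformly in $i$.
\end{lemma}

\begin{proof}
Consider a sequence of solutions and indices with $H\to0$. The functions $\mu_i^\sigma u(x_i+\mu_i\,\cdot)$ converge to $U$ in $C^1_{\rm loc}$. Fix $\psi_0,\dots,\psi_N\in C_c^\infty(\R^N)$ that are dual in $L^2$ to the $N+1$ functions in Proposition \ref{P22}. By the inverse function theorem there are $x=x_i+o(\mu_i)$ and $\mu=(1+o(1))\mu_i$ such that
\[
v=\mu^\sigma u(x+\mu\,\cdot),\qquad \phi=v-U
\]
satisfy $\int\phi\,\psi_l=0$ for all $l$. Put $\Lambda=r_i/2\mu\to\infty$ and $\theta=\Lambda^{-\beta}\asymp\theta_i$. In $B_\Lambda$ we have $v\asymp U$, $|\nabla v|\le CU/(1+|y|)$, and
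\begin{equation} \label{311}
-\divg\big(\A(\nabla v)-\A(\nabla U)\big)=v^{p^*-1}-U^{p^*-1}+\lambda\mu^pv^{p-1}-\tilde e,
\end{equation}
where $0\le\tilde e\le\mu^{N-\sigma}H^{p-1}=o(\mu^p)$. By \eqref{305}, $\mu^p\le C\theta$. Moreover,
\[
\int_{B_\Lambda}\tilde e\,U\le CH^{p-1}\int_{B_i}U_i\le C(\mu^p+H^pr_i^N)\le C\theta.
\]

Let $\varpi=(|\nabla U|+|\nabla v|)^{p-2}$ and ${\cal N}=\int_{B_\Lambda}U^{p^*-2}\phi^2$. Then
\[
(\A(\nabla v)-\A(\nabla U))\cdot\nabla\phi\ge c\,\varpi|\nabla\phi|^2,\qquad|\A(\nabla v)-\A(\nabla U)|\le C\varpi|\nabla\phi|.
\]
Let $\xi$ be a cutoff function supported in $B_\Lambda$ and equal to $1$ in $B_{\Lambda/2}$. Testing \eqref{311} with $\xi\phi$ and using the pointwise bounds in $B_\Lambda\setminus B_{\Lambda/2}$ gives
\begin{equation} \label{312}
\int_{B_\Lambda}\varpi|\nabla\phi|^2\le C({\cal N}+\theta).
\end{equation}
We have $\varpi\asymp|y|^{\beta+2-N}$ for $|y|\ge1$, and $\varpi\ge c|y|$ in $B_2$. So Hardy's inequality yields
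\begin{equation} \label{313}
\int_{B_1}|y|^{-1}\phi^2+\int_{B_\Lambda\setminus B_1}|y|^{\beta-N}\phi^2\le C({\cal N}+\theta).
\end{equation}

We claim that ${\cal N}=o(\theta)$. Along a subsequence, $\phi/\sqrt{{\cal N}+\theta}$ converges weakly in $H^1_{\rm loc}(\R^N\setminus\set0)$ to a function $\hat\phi$. Since $U^{p^*-2}\asymp|y|^{\beta-N-p'}$ at infinity, \eqref{313} shows that the convergence is strong in $L^2(U^{p^*-2}dy)$. By \eqref{311} and $\mu^p\le C\theta$, the equation $L\hat\phi=0$ holds against $C^1_c$ functions that are constant near the origin.

By \eqref{312}, $\int|\nabla U|^{p-2}|\nabla\hat\phi|^2<\infty$, and in fact $\hat\phi\in X$. Indeed, we can cut $\hat\phi$ off at infinity by \eqref{313}. Near the origin we can interpolate between $\hat\phi$ and its mean on $B_{2\rho}\setminus B_\rho$, with an error that tends to zero with $\rho$ by the Poincar\'e inequality on that annulus. Now Proposition \ref{P22} and the orthogonality conditions give $\hat\phi=0$, which proves the claim.

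Next test \eqref{311} with $\xi_\rho^2\,\phi$, where $\xi_\rho$ is a fixed cutoff function equal to $1$ in $B_\rho$ and $\rho\ge1$. This gives $\int_{B_\rho}\varpi|\nabla\phi|^2\le C_\rho\,{\cal N}+o(\mu^p)=o(\theta)$. With \eqref{312} we obtain
\begin{equation} \label{314}
{\cal N}+\int_{B_\Lambda}(1+|y|)^{-p'}\varpi|\nabla\phi|^2=o(\theta).
\end{equation}

Finally test \eqref{311} with $\xi V$. We have $|\nabla(\xi V)|\le C(1+|y|)^{-p'}|\nabla U|$ and
\[
|\A(\nabla v)-\A(\nabla U)-D\A(\nabla U)\nabla\phi|\,|\nabla U|\le C\varpi|\nabla\phi|^2.
\]
So by \eqref{314} we may linearize at $U$ with an error $o(\theta)$. The terms containing $\nabla\xi$ are $O(\theta\Lambda^{-p'})$. Also $\int\tilde e\,\xi V=o(\theta)$, because $V/U\to0$ at infinity. Hence, by \eqref{202},
\[
-\frac{p^*}N\int\xi\,U^{p^*-1}\phi=c_1\mu^p+o(\theta).
\]
On the other hand, $\int_{|y|>\Lambda/2}U^{p^*}=O(\theta\Lambda^{-p'})$, so
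\[
\frac1N\int_{B_i}u^{p^*}=c^*+\frac{p^*}N\int\xi\,U^{p^*-1}\phi+O({\cal N})+o(\theta).\qedhere
\]
\end{proof}

\section{A modified functional}

Fix $K_0$ such that
\begin{equation} \label{401}
\lambda\norm[p]{w}^p\le\tfrac12\norm[p]{\nabla w}^p+K_0\norm[1]{w}^p\quad\forall w\in W.
\end{equation}
Let $K\ge2^pK_0$, $\eta\in(0,1)$, and $R\ge1$. For small $\eps>0$ put $h=R\eps$. Define $g(t)=\lambda|t|^{p-2}t+|t|^{p^*-2}t$ for $t\ge-h$ and $g(t)=g(-h)$ for $t<-h$. Let $G(t)=\int_0^tg$ and $\chi(t)=\sqrt{\eps^4+(t^+)^2}-\eps^2$. The function $\chi$ is convex, $0\le\chi'\le1$, and $t^+-\eps^2\le\chi(t)\le t^+$. Set
\begin{gather*}
\widetilde E(u)=\int_\Omega\Big(\frac1p|\nabla u|^p-G(u)\Big),\qquad M(u)=\int_\Omega\chi(u),\\
P(u)=K\big[(M(u)-\eta\eps)^+\big]^p,\qquad I_t=\widetilde E+tP\quad(1\le t\le2).
\end{gather*}
The truncation excludes negative bubbles, and the penalty $P$ keeps the background from becoming positive. A critical point of $I_t$ with $u\ge-h$ and $M(u)\le\eta\eps$ solves \eqref{101}. For $0<a<1<A$ and an integer $j$, let
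\[
{\cal W}_j=\set{u\in W:\ I_1(u)\ge jc^*-A\eps^p,\ \ I_2(u)\le jc^*-a\eps^p}.
\]
Note that $P\le A\eps^p$ on ${\cal W}_j$.

\subsection{Removal of the modification}

\begin{proposition} \label{P41}
Given $K$, $a$, and $A$, there are $\eta$ and $R$ such that the following holds for all small $\eps$. If $j\le A\eps^{p-q}$, $t\in[1,2]$, and $u\in{\cal W}_j$ is a critical point of $I_t$, then $u$ solves \eqref{101} and satisfies the estimates of Theorem \ref{T11} with $n=j$.
\end{proposition}

\begin{proof}
Fix $\eta$ and $R$ for now, and take a sequence of such critical points with $\eps\to0$. We pass to subsequences freely. The constants $c$ and $C$ do not depend on $\eta$ or $R$, whereas $C_R$ and the terms $O(\cdot)$ and $o(\cdot)$ may.

\emph{Step 1: the energy.} We have
\[
-\Delta_pu=g(u)-\tau\chi'(u),\qquad\tau=tKp\,\big[(M(u)-\eta\eps)^+\big]^{p-1}.
\]
Since $P(u)\le A\eps^p$, we have $\norm[1]{u^+}\le C\eps$ and $\tau\le C\eps^{p-1}$. So \eqref{301} holds with $H=C_R\,\eps$, and Theorem \ref{T31} applies. Since $-\Delta_pu^-\le2\lambda(u^-)^{p-1}$, Moser iteration gives
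\begin{equation} \label{402}
\norm[\infty]{u^-}\le C_*\norm[1]{u^-},
\end{equation}
where $C_*$ depends only on $N$, $p$, $\lambda$, and $\Omega$.

Computing $\widetilde E(u)-\frac1p\widetilde E'(u)u$ and using Theorem \ref{T31} (v) gives
\[
\widetilde E(u)=nc^*-{\cal X}-\frac\tau p\int_\Omega u\chi'(u)+o(\eps^p),\qquad{\cal X}=c_1\sum\mu_i^p+\frac{|g(-h)|}{p'}\int_\Omega(u^--h)^+.
\]
Thus $\widetilde E(u)$ is within $O(\eps^p)$ of both $nc^*$ and $jc^*$, and so $n=j$. Since $P(u)\le\frac\tau p\int u\chi'(u)\le\tau\norm[1]{u^+}$, the definition of ${\cal W}_j$ gives
\begin{equation} \label{403}
(a-o(1))\,\eps^p-\tau\norm[1]{u^+}\le{\cal X}\le(A+o(1))\,\eps^p.
\end{equation}
By the H\"older inequality,
\begin{equation} \label{404}
\sum\mu_i^\sigma\le n^{1/q}\Big(\sum\mu_i^p\Big)^{1-1/q}\le C\eps^{p-1}.
\end{equation}

\emph{Step 2: the limit equation.} Let $\overline u/\eps\rightharpoonup w$ in $W$. The distributions $-\Delta_p(\overline u/\eps)$ are bounded below and bounded in $W^*$, hence locally bounded as measures. By the theorem of Boccardo and Murat \cite{BM}, the gradients converge a.e. Theorem \ref{T31} (i) and \eqref{404} give
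\[
\sum_i\int_{\frac12B_i}\big(u^{p-1}+|\nabla u|^{p-1}\big)\le C\sum r_i\,\mu_i^\sigma=o(\eps^{p-1}).
\]
Also $\norm[p]{u}\le C_R\,\eps$ by (i)--(iii). Therefore $u/\eps\to w$ in $L^s$ for all $s<p$, and $\A(\nabla u/\eps)\to\A(\nabla w)$ in $L^1$.

Let $\nu$ and $\mathfrak n$ be the weak limits, as measures in $\Omega$, of $\eps^{1-p}(u^+)^{p^*-1}dx$ and $\eps^{q-p}\sum\delta_{x_i}$. The integral of $(u^+)^{p^*-1}$ is at most $C\mu_i^\sigma$ over $B_i$, and it is $O(\eps^{p^*-1})$ over the rest of $\Omega$. So $\nu(\Omega)+\mathfrak n(\Omega)\le C$. Put $v=w^-$ and $\overline\tau=\lim\eps^{1-p}\tau$. Then
\begin{equation} \label{405}
-\Delta_pw=\lambda(w^+)^{p-1}-\lambda(v\wedge R)^{p-1}-\overline\tau b+\nu,
\end{equation}
where $0\le b\le1$ and $b=1$ on $\set{w>0}$. In particular, $\nu\in W^*$. So $\nu$ vanishes on sets of zero $p$-capacity and acts on $W$ by integration of quasicontinuous representatives (see \cite{HKM}). We use these representatives below.

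Let $v_\rho(x)$ be the mean of $v$ over $B_{2\rho}(x)$. Note that $\mu_i^\sigma=(\mu_i^{p-\sigma})^{q-1}$. So Theorem \ref{T31} (iv) and the local bound for the subsolution $u^-$ give $\nu\le C(v_\rho+C_R\,\rho)^{q-1}\mathfrak n$ in $\set{d>2\rho}$. As $\rho\to0$, $v_\rho\to v$ quasi everywhere, hence $\nu$-a.e. It follows that
\begin{equation} \label{406}
\nu\le Cv^{q-1}\,\mathfrak n.
\end{equation}

\emph{Step 3: the choice of $\eta$.} By \eqref{406}, $\int w^+d\nu=0$. Testing \eqref{405} with $w^+$ gives
\begin{equation} \label{407}
\norm[p]{\nabla w^+}^p+\overline\tau\norm[1]{w^+}=\lambda\norm[p]{w^+}^p.
\end{equation}
If $\norm[1]{w^+}\ge2\eta$, then $\overline\tau\ge2K_0\norm[1]{w^+}^{p-1}$, which contradicts \eqref{401}. So $\norm[1]{w^+}<2\eta$. Consequently $\overline\tau\le C\eta^{p-1}$ and $\norm[p]{\nabla w^+}\le C\eta$.

Next we bound $v$ from below. If $C_*\norm[1]{v}<1$, then $u>-h$ for small $\eps$ by \eqref{402}. In that case \eqref{402}, \eqref{403}, and Theorem \ref{T31} (iii), (iv), with $\rho\to0$, give $a\le C\norm[1]{v}^q+C\eta^p$. So in all cases $\norm[1]{v}\ge c$ when $\eta$ is small. Since $\norm[\infty]{v}\le C_*\norm[1]{v}$, it follows that
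\begin{equation} \label{408}
|\set{v\ge c}|\ge c.
\end{equation}

Now test \eqref{405} with $\xi^p(v+\eta)^{1-p}$, where $\xi\in C_c^\infty(\Omega)$ and $0\le\xi\le1$. Young's inequality gives
\[
\int\xi^p|\nabla\log(v+\eta)|^p\le C_\xi\Big(1+\eta^{1-p}\int\big(|\nabla w^+|^{p-1}+(w^+)^{p-1}\big)+\int(v+\eta)^{1-p}d\nu\Big).
\]
By \eqref{406} and $q>p$, the last integral is at most $C\mathfrak n(\Omega)+\nu(\Omega)$. So the right-hand side is bounded independently of $\eta$ and $R$. Let $D\Subset\Omega$ be a smooth connected subdomain with $|\Omega\setminus D|$ small. The Poincar\'e inequality in $D$ and \eqref{408} give
\[
|\set{v=0}\cap D|\le C_D\,|\log\eta|^{-p}
\]
for small $\eta$. Choosing first $D$ and then $\eta$, we make $|\set{w>0}|$ so small that \eqref{407} and the Sobolev inequality force $w^+=0$. Fix such an $\eta$, which does not depend on $R$. Then $M(u)=o(\eps)$, and $P(u)=\tau=0$ for small $\eps$.

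\emph{Step 4: the choice of $R$.} We claim that $C_*\norm[1]{v}<R$ for every such limit $v$, provided that $R$ is large. By \eqref{405} and \eqref{403}, $z=v/R$ satisfies
\[
-\Delta_pz=\lambda(z\wedge1)^{p-1}-R^{1-p}\nu,\qquad\int_\Omega(z-1)^+\le CR^{-p}.
\]
In particular, $z$ is bounded in $W\cap L^\infty$. Suppose that the claim fails along a sequence $R\to\infty$. Then $z\rightharpoonup z_\infty\ne0$ with $0\le z_\infty\le1$. Testing with $z-z_\infty$ and using $\nu(\Omega)\le C$ shows that the convergence is strong. So $z_\infty$ is a nonnegative eigenfunction of $-\Delta_p$ with eigenvalue $\lambda$. This is impossible because $\lambda>\lambda_1$.

Fix such an $R$. By \eqref{402}, $u>-h$ for small $\eps$. Hence $u$ solves \eqref{101}, and $a\eps^p\le nc^*-E(u)\le A\eps^p$. It only remains to bound $n$ from below. By \eqref{403} and Theorem \ref{T31} (iii), $\sum_{d(x_i)\ge\rho}\mu_i^p\ge c\,\eps^p$ for a small fixed $\rho$. Each term is at most $C_R\,\eps^q$ by (iv), so $n\ge\eps^{p-q}/C_R$.
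\end{proof}

\subsection{Palais--Smale sequences}

\begin{lemma} \label{L42}
If $\inf\set{\norm{I_t'(u)}:u\in{\cal W}_j,\ 1\le t\le2}=0$, then some $I_t$ has a critical point in ${\cal W}_{j'}$ for some integer $j'\le j$.
\end{lemma}

\begin{proof}
Let $u_m\in{\cal W}_j$, $t_m\to t$, and $I_{t_m}'(u_m)\to0$. Testing with $u_m^-$ shows that $u_m^-$ is bounded in $W$. Since $P(u_m)$ is bounded, so is $P'(u_m)u_m$. Then $I_{t_m}(u_m)-\frac1pI_{t_m}'(u_m)u_m$ gives $\int(u_m^+)^{p^*}\le C+o(\norm{u_m})$, and hence $u_m$ is bounded. Let $u_m\rightharpoonup u$.

The functional $I_t-E_0$ and its derivative are continuous along weakly convergent sequences. So the usual splitting argument applies (see \cite{MW}). Along a subsequence, $\nabla u_m\to\nabla u$ a.e., $I_t'(u)=0$, $E_0'(u_m-u)\to0$, and
\[
I_s(u_m)=I_s(u)+E_0(u_m-u)+o(1),\quad s=1,2.
\]
By Proposition \ref{P23}, $E_0(u_m-u)\to lc^*$ for an integer $l\ge0$. Thus $u\in{\cal W}_{j-l}$.
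\end{proof}

\section{Linking geometry}

Put $\mu_\eps=\eps^{q/p}$, so that $\mu_\eps^p=\eps^q$ and $\mu_\eps^\sigma=\eps^{q-1}$. Let
\[
\kappa_1=(2\lambda)^{1/(p-1)}R,\qquad{\cal K}=\set{u\in W:u\ge-\kappa_1\eps\zeta}.
\]
For small $\eps$ we have $|g(-h)|\le(\kappa_1\eps)^{p-1}$. The convexity of $|\xi|^p$ then gives
\begin{equation} \label{501}
I_t\big(u\vee(-\kappa_1\eps\zeta)\big)\le I_t(u)\quad\forall u\in W.
\end{equation}

\subsection{A Sobolev inequality for concentrated functions}

Let $Q=(-\frac12,\frac12)^N$ and $O=Q\setminus B_{1/4}$.

\begin{lemma} \label{L51}
There is $\delta_1\in(0,m_0/8)$ with the following property. Let $0<\mu<1/16$, and let $v\in W^{1,p}(Q)$ have mean zero on $O$. Assume that
\[
\frac{m_0}2\le\int_Q(v^+)^{p^*}\le2m_0,\qquad\int_{Q\setminus B_\mu}(v^+)^{p^*}\le2\delta_1,
\]
and that ${\cal D}:=\norm[p]{\nabla v}^p-S\norm[p^*]{v^+}^p\le1$. Then ${\cal D}\ge-C\mu^\beta$ and
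\begin{gather}
{\cal E}(r):=\int_{Q\setminus B_r}|\nabla v|^p\le C\big({\cal D}^++(\mu/r)^\beta\big),\quad\mu\le r\le1/4, \label{502}\\
\int_Q(v^+)^{p^*-1}\le C({\cal D}^++\mu^\sigma),\qquad\int_Q|v|^p\le C({\cal D}^++\mu^p). \label{503}
\end{gather}
\end{lemma}

\begin{proof}
Extending $v$ into $B_r$ shows that $\norm[L^{p^*}(Q\setminus B_r)]{v}^p\le C{\cal E}(r)$ uniformly for $r\le1/4$. For $\mu\le r\le1/8$ let
\[
m(r)=\int_{B_r}(v^+)^{p^*-1},\qquad\mathfrak m(r)=\int_{Q\setminus B_r}(v^+)^{p^*},
\]
and let $\psi\in{\cal D}^{1,p}(\R^N)$ solve $-\Delta_p\psi=(v^+)^{p^*-1}1_{B_r}$. By the Sobolev inequality,
\[
\norm[p]{\nabla\psi}^{p-1}\le S^{-1/p}\norm[L^{p^*}(B_r)]{v^+}^{p^*-1}.
\]
Testing with $\psi\wedge b$, where $b=\min_{\partial B_{2r}}\psi$, gives $b^{p-1}r^{N-p}\le Cm(r)$. Since $\psi$ is positive and $p$-harmonic outside $B_r$, it follows that $|\nabla\psi|^{p-1}\le Cm(r)\,r^{1-N}$ in $B_{3r}\setminus B_{2r}$.

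Now test the equation for $\psi$ with $\xi v$, where $\xi$ is a cutoff function supported in $B_{3r}$ and equal to $1$ in $B_{2r}$. We obtain
\[
S^{1/p}\norm[L^{p^*}(B_r)]{v^+}\le\norm[L^p(B_{2r})]{\nabla v}+Cm(r)\,r^{-\sigma}{\cal E}(2r)^{1/p}.
\]
All the terms are bounded. Raising to the power $p$ and using Young's inequality gives
\begin{equation} \label{504}
\tfrac12\,{\cal E}(2r)\le{\cal D}+C\mathfrak m(r)+Cm(r)^{p'}r^{-\beta}.
\end{equation}

Let $b_r={\cal D}^++(\mu/r)^\beta$. We prove that ${\cal E}(r)\le C_2b_r$ by induction over the dyadic radii $r\in[\mu,1/4]$. This holds for the smallest one if $C_2$ is large. Assume that it holds for all dyadic $\rho\le r$. Since $p^*-1>p$,
\[
\mathfrak m(\rho)+\mathfrak m(\rho)^{1-1/p^*}\le C\delta_1^{(p^*-1-p)/p^*}{\cal E}(\rho)\le b_\rho
\]
if $\delta_1$ is small in terms of $C_2$. The H\"older inequality on dyadic annuli and $\beta>\sigma$ then give
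\[
m(r)\le C\mu^\sigma+C\sum_{\rho\le r}\rho^\sigma b_\rho\le C(\mu^\sigma+r^\sigma{\cal D}^+).
\]
So \eqref{504} gives $\frac12{\cal E}(2r)\le{\cal D}+Cb_r$, with $C$ independent of $C_2$. This closes the induction and proves \eqref{502}. With $r=1/8$ it also gives ${\cal D}\ge-C\mu^\beta$. Finally, \eqref{503} follows from \eqref{502} by the H\"older inequality on dyadic annuli, since $\beta>p$.
\end{proof}

\subsection{The linking set}

Let $\Omega_0\Subset\Omega$ be a nonempty open set and let $L_1\ge1$. Both are fixed in Proposition \ref{P52} below. Define $\ell$ by $\ell^N=\eps^{q-p}/L_1$. A direct computation gives
\begin{equation} \label{505}
(\mu_\eps/\ell)^\beta=O(\ell^{p'}\eps^q).
\end{equation}
Let $Q_1,\dots,Q_k$ be the cubes of a grid of side $\ell$ that meet $\Omega_0$. For small $\eps$ they lie in $\Omega$, and $k\le|\Omega|L_1\eps^{p-q}$. Let $z_i$ be the center of $Q_i$ and let $O_i=Q_i\setminus B_{\ell/4}(z_i)$. For $u\in W$, let $u_i$ be the mean of $u$ on $O_i$, and define
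\[
\mu_i(u)=\mu_\eps\big(1+(u_i^-/\eps)^{p-1}\big)^{1/\sigma},\qquad\G(u)=\int_{\Omega\setminus\bigcup B_{\ell/4}(z_i)}|\nabla u|^p.
\]
On ${\cal K}$ we have $\mu_\eps\le\mu_i(u)\le C_R\,\mu_\eps$. Let $\Xi(y)=\big(y/(1\vee|y|),\,1\wedge|y|,\,1\big)\in\R^{N+2}$ and
\[
\Phi_i(u)=\int_{Q_i}\Xi\Big(\frac{x-z_i}{\mu_i(u)}\Big)(u^+)^{p^*}dx-(0,\delta_1,m_0),\qquad\Phi=(\Phi_1,\dots,\Phi_k).
\]
The equation $\Phi_i(u)=0$ prescribes the center, the width, and the mass of $u^+$ in $Q_i$.

\begin{proposition} \label{P52}
There are $\Omega_0$, $L_1$, $K\ge2^pK_0$, $A>2$, and $c>0$, independent of $\eta$ and $R$, such that for small $\eps$ we have $k\le A\eps^{p-q}$ and
\[
I_1(u)\ge kc^*+c\,\G(u)-(A-2)\,\eps^p
\]
for all $u\in{\cal K}$ with $\Phi(u)=0$ and $\G(u)\le\eps$.
\end{proposition}

\begin{proof}
The constants $c$ and $C$ below do not depend on $\Omega_0$, $L_1$, $\eta$, or $R$, but the required smallness of $\eps$ does. Write $\G=\G(u)$ and $\mu_i=\mu_i(u)$. Extend $u$ from each $O_i$ to $Q_i$ to obtain $\tilde u\in W$ that agrees with $u$ outside the balls $B_{\ell/4}(z_i)$ and satisfies $\norm[p]{\nabla\tilde u}^p\le C\G$. Then
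\begin{equation} \label{506}
\sum\ell^N|u_i|^{p^*}\le C\int_\Omega|\tilde u|^{p^*}\le C\G^{p^*/p}=o(1)\,\G.
\end{equation}

Fix $i$. Put $\hat u=\ell^\sigma u(z_i+\ell\,\cdot)$, $b=\ell^\sigma u_i$, $v=\hat u-b$, and $\mu=\mu_i/\ell$. Both $b$ and $\mu$ tend to zero, uniformly in $i$ and $u$. So $v$ satisfies the hypotheses of Lemma \ref{L51}, except possibly ${\cal D}\le1$.

There is $c_2\in(0,1)$, depending only on $N$ and $p$, such that if $|b|,\mu,{\cal D}\le c_2$, then
\begin{equation} \label{507}
\int_Q(\hat u^+)^{p^*-1}\ge c_2\,\mu^\sigma.
\end{equation}
Otherwise we get a sequence of functions $\mu^\sigma\hat u^+(\mu\,\cdot)$ that tend to zero in $L^{p^*-1}$, with Dirichlet integrals at most $m_0+o(1)$. Their $p^*$-th powers have mass $m_0$ and are tight by \eqref{502}. By the concentration compactness lemma \cite{Lions}, these powers converge to a single Dirac mass. The first component of $\Phi_i(u)=0$ puts this mass at the origin, and the second then gives $\delta_1=0$, which is absurd.

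Suppose that ${\cal D}\le c_2$. Using \eqref{507} if $b\le0$ and \eqref{503} if $b>0$, we get
\[
\int_Q(v^+)^{p^*}\ge m_0+c\,b^-\mu^\sigma-Cb^+(\mu^\sigma+{\cal D}^+)-C|b|^{p^*}.
\]
Insert this into $\norm[p]{\nabla v}^p={\cal D}+S\norm[p^*]{v^+}^p$ and use Lemma \ref{L51}. Since $\mu^\beta\le\mu_i^p$ by \eqref{505}, in the original variables we obtain
\begin{multline} \label{508}
\int_{Q_i}|\nabla u|^p-2^p\lambda\int_{Q_i}|u-u_i|^p\\
\ge m_0+c\int_{O_i}|\nabla u|^p+c\,u_i^-\mu_i^\sigma-C\big(\mu_i^p+u_i^+\mu_\eps^\sigma+\ell^N|u_i|^{p^*}\big).
\end{multline}
If instead ${\cal D}>c_2$, then $\norm[p]{\nabla v}^p-m_0\ge c\norm[p]{\nabla v}^p\ge c$, and \eqref{508} follows from the Poincar\'e inequality.

Since $\sigma>p-1$, the definition of $\mu_i(u)$ gives
\[
c\,u_i^-\mu_i^\sigma-C\mu_i^p\ge c\,\eps^{q-p}(u_i^-)^p-C\eps^q=cL_1\ell^N(u_i^-)^p-C\eps^q.
\]
Also $G(t)\le\frac{2\lambda}p|t|^p+\frac1{p^*}(t^+)^{p^*}$ and $\sum\ell^Nu_i^+\le C\norm[1]{u^+}$. Summing \eqref{508} and using \eqref{506} therefore gives
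\begin{equation} \label{509}
\widetilde E(u)\ge kc^*+c\,\G+cL_1\sum\ell^N(u_i^-)^p-C\norm[p]{\tilde u}^p-CL_1\big(\eps^p+\eps^{p-1}\norm[1]{u^+}\big).
\end{equation}

By the Rellich theorem, for each $\gamma>0$ there are $\Omega_0$ and $C_\gamma$ such that $\norm[p]{w}^p\le\gamma\norm[p]{\nabla w}^p+C_\gamma\norm[L^1(\Omega_0)]{w}^p$ for all $w\in W$. Moreover, $\norm[L^1(\Omega_0)]{\tilde u}\le\sum\ell^N|u_i|+C\ell\,\G^{1/p}$. Hence
\[
\norm[p]{\tilde u}^p\le(C\gamma+o(1))\,\G+CC_\gamma\Big(\sum\ell^N(u_i^-)^p+\norm[1]{u^+}^p\Big).
\]
Choose $\gamma$ small, which fixes $\Omega_0$, and then choose $L_1$ large. Then \eqref{509} becomes
\[
\widetilde E(u)\ge kc^*+c\,\G-C_3\big(\eps^p+\norm[1]{u^+}^p\big),
\]
with $C_3$ independent of $\eta$ and $R$. Finally $P(u)\ge K[(\norm[1]{u^+}-2\eps)^+]^p$, so it suffices to take $K$ large and then $A$ large.
\end{proof}

\subsection{The cost of adding a bubble}

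Fix $t_1>1$ with $t_1^{p^*-p}<p^*/p$. Let $J(t)=m_0\,(t^p/p-t^{p^*}/p^*)$. Its maximum is $c^*$, attained only at $t=1$. For $\Lambda>1$ let
\[
Y=\set{x\in\Omega:d(x)\ge1/\Lambda}\times[1/\Lambda,\Lambda]\times[1/2,t_1]\subset\R^{N+2}.
\]
Put $\rho_\eps=\ell/|\log\eps|$. For $y=(x,s,t)\in Y$ and $0\le\kappa\le\kappa_1$, define
\[
\omega(y,\kappa)=t\,\big(U_{x,s\mu_\eps}-U_{x,s\mu_\eps}(\rho_\eps)\big)^+-\kappa\eps\zeta,
\]
where $U_{x,s\mu_\eps}(\rho_\eps)$ is the value on $\partial B_{\rho_\eps}(x)$. This value is $o(\eps)$ by \eqref{505}.

\begin{lemma} \label{L53}
There are $C_4,c_4>0$, independent of $\eta$, $R$, and $\Lambda$, with the following property. Let $\omega=\omega(y,\kappa)$, and let $u\in W$ satisfy $u\ge-\kappa\eps\zeta$ and $M(u)=O(\eps)$. Then, uniformly as $\eps\to0$, we have $M(u\vee\omega)\le M(u)+o(\eps\ell^N)$ and
\[
I_l(u\vee\omega)\le I_l(u)+J(t)+\eps^q\big(C_4\,\kappa\,\zeta(x)\,s^\sigma-c_4\,s^p+o(1)\big),\quad l=1,2.
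\]
\end{lemma}

\begin{proof}
Let $B=B_{\rho_\eps}(x)$ and $\mu=s\mu_\eps$. Note that $\eps^p|B|=o(\eps^q)$. By the H\"older inequality, $\int\omega^+\le C\mu\,|B|^{1/p'}=o(\eps\ell^N)$. This gives the first claim and shows that $P$ increases by $o(\eps^q)$.

Outside $B$ we have $u\vee\omega=u$. Writing $\widetilde E_B$ for the part of the integral over $B$,
\[
\widetilde E(u\vee\omega)=\widetilde E(u)+\widetilde E_B(\omega)-\widetilde E_B(u\wedge\omega).
\]
The function $v=(u\wedge\omega)^+$ lies in $W^{1,p}_0(B)$, and $\int v^{p^*}\le t_1^{p^*}m_0$. So $\int v^{p^*}\le t_1^{p^*-p}\int|\nabla v|^p$ and $\int v^p\le C\rho_\eps^p\int|\nabla v|^p$. By the choice of $t_1$, $\widetilde E_B(v)\ge0$, and hence $\widetilde E_B(u\wedge\omega)\ge-o(\eps^q)$.

Since $\int_B|\nabla U_{x,\mu}|^{p-1}\le C\mu^\sigma\rho_\eps$, we have $\int_B|\nabla\omega|^p\le t^pm_0+o(\eps^q)$. Finally, $\omega^+\ge(tU_{x,\mu}-b)^+$ for a constant $b=\kappa\eps\zeta(x)+o(\eps)$. So
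\[
\int(\omega^+)^{p^*}\ge t^{p^*}m_0-Cb\mu^\sigma,\qquad\int(\omega^+)^p\ge c\,\mu^p.
\]
These estimates and $G\ge0$ give the required bound for $\widetilde E_B(\omega)$.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{T11}}

\emph{Step 1: the constants.} Take $\Omega_0$, $L_1$, $K$, and $A$ from Proposition \ref{P52}. Since $\lambda>\lambda_1$, there is $\varphi\in C_c^\infty(\Omega)$ with $0\le\varphi\le\zeta$ and $\int|\nabla\varphi|^p<\lambda\int\varphi^p$. For small $\kappa_0\in(0,(2\lambda)^{1/(p-1)})$, the function $u_0=-\kappa_0\eps\varphi$ satisfies
\[
I_1(u_0)=I_2(u_0)\le-2a\eps^p,\qquad a=c\,\kappa_0^p<1.
\]
Because $q>p$, we can fix $\kappa_0$ so small that
\[
\max_{s>0}\big(C_4\,\kappa_0\norm[\infty]{\zeta}s^\sigma-c_4\,s^p\big)=C\kappa_0^q\le\frac a{2A}.
\]
Now take $\eta$ and $R$ from Proposition \ref{P41}.

Consider the map
\[
\Phi^0(\xi,s,t)=\int_{\R^N}\Xi\;(tU_{\xi,s})^{p^*}-(0,\delta_1,m_0).
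\]
Its last component vanishes only for $t=1$. Its first component vanishes at $\xi=0$, and it has a positive definite derivative in $\xi$ because $y/(1\vee|y|)$ is the gradient of a convex function. For $\xi=0$, the middle component has a positive derivative in $s$. So $\Phi^0$ has exactly one zero $(0,s_0,1)$, and this zero is nondegenerate. For $(s,t)$ in a compact subset of $(0,\infty)^2$, $|\Phi^0|$ is bounded below outside any neighborhood of the zero.

Recall that $\mu_\eps\le\mu_i(u)\le C_R\,\mu_\eps$ on ${\cal K}$. Choose $\Lambda$ so large that $d>2/\Lambda$ on $\Omega_0$, $[s_0/2,2C_Rs_0]\subset(1/\Lambda,\Lambda)$, and
\[
C_4\,\kappa_1\zeta(x)\,s^\sigma-c_4\,s^p\le\frac a{4A}\quad\text{if }d(x)=1/\Lambda\text{ or }s\in\set{1/\Lambda,\Lambda}.
\]
On the rest of $\partial Y$ we have $J(t)<c^*$. Take continuous functions $\vartheta:Y\to[0,1]$ and $\kappa:Y\to[\kappa_0,\kappa_1]$, independent of $\eps$, such that $\vartheta=1$ on $\partial Y$, $\kappa=\kappa_1$ where $\vartheta>0$, and $\kappa=\kappa_0$ outside a sufficiently small neighborhood of $\partial Y$. Write $\omega(y)=\omega(y,\kappa(y))$. For small $\eps$, Lemma \ref{L53} gives
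\begin{equation} \label{601}
I_l(u\vee\omega(y))\le I_l(u)+c^*+\frac aA\,\eps^q,\quad l=1,2,
\end{equation}
for all $y\in Y$, whenever $u\ge-\kappa(y)\,\eps\zeta$ and $M(u)=O(\eps)$.

By Proposition \ref{P41}, it suffices to show that for each small $\eps$ the hypothesis of Lemma \ref{L42} holds for some $j\in\set{0,\dots,k}$. The resulting solutions change sign, since for $\lambda>\lambda_1$ Picone's inequality excludes nontrivial solutions of one sign. Suppose then that, for arbitrarily small $\eps$, the hypothesis fails for every such $j$.

\emph{Step 2: deformations.} There is $\gamma=\gamma(\eps)>0$ such that for $0\le j\le k$ and $u\in{\cal W}_j$, the segment joining $I_1'(u)$ and $I_2'(u)$ has distance greater than $\gamma$ from the origin. By the separation theorem, there is a unit vector on which both derivatives are less than $-\gamma$. A partition of unity gives a bounded locally Lipschitz vector field on $W$ along which $I_1$ and $I_2$ are nonincreasing, and decrease at a rate of at least $\gamma$ on the closed set ${\cal W}_j$. We may assume that the field vanishes where $P\ge2A\eps^p$.

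Speed up its flow and compose it with the truncation in \eqref{501}. This gives a continuous map $\varphi_j:{\cal K}\times[0,1]\to{\cal K}$ with the following properties.
\begin{enumerate}
\item[(a)] $\varphi_j(u,0)=u$.
\item[(b)] $I_l(\varphi_j(u,\tau))\le I_l(u)$ for $l=1,2$, and $M(\varphi_j(u,\tau))\le M(u)\vee C\eps$.
\item[(c)] If $I_2(u)\le jc^*-a\eps^p$ and $\tau\ge1/(k+1)$, then $I_1(\varphi_j(u,\tau))\le jc^*-A\eps^p$.
\end{enumerate}

\emph{Step 3: a homotopy.} We add the bubble $\omega(y_i)$ at time $\vartheta(y_i)$, and we deform between consecutive additions. Given $\mathbf y=(y_1,\dots,y_k)\in Y^k$, relabel the entries so that the numbers $\vartheta_j=\vartheta(y_j)$ are nondecreasing, and put $\vartheta_{k+1}=1$. For $\tau\in[0,1]$ define
\[
v_0=\varphi_0(u_0,\tau\vartheta_1),\qquad v_j=\varphi_j\big(v_{j-1}\vee\omega(y_j),\,\tau(\vartheta_{j+1}-\vartheta_j)\big),\qquad\Psi(\tau,\mathbf y)=v_k.
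\]
By (a) and the commutativity of $\vee$, the result does not depend on how ties are ordered. So $\Psi:[0,1]\times Y^k\to{\cal K}$ is continuous and invariant under permutations of the entries. Moreover,
\begin{equation} \label{602}
\Psi(0,\mathbf y)=u_0\vee\omega(y_1)\vee\dots\vee\omega(y_k),\qquad\Psi(\tau,\mathbf y)\ge\omega(y_j)\ \text{ if }y_j\in\partial Y.
\end{equation}

Estimate \eqref{601} applies at every addition. Indeed, if $\vartheta_j=0$, then $v_{j-1}\ge u_0\ge-\kappa_0\eps\zeta$. If $\vartheta_j>0$, then $\kappa(y_j)=\kappa_1$ and $v_{j-1}\in{\cal K}$. Also $M\le C\eps$ throughout, by (b) and Lemma \ref{L53}. Since $k\eps^q\le A\eps^p$,
\begin{equation} \label{603}
I_2(v_j)\le I_2(v_{j-1}\vee\omega(y_j))\le jc^*-a\eps^p,\quad 1\le j\le k.
\end{equation}
When $\tau=1$, one of the $k+1$ deformations runs for a time of at least $1/(k+1)$. By (b), (c), and \eqref{601},
\begin{equation} \label{604}
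I_1(\Psi(1,\mathbf y))\le kc^*-(A-1)\,\eps^p\quad\forall\mathbf y\in Y^k.
\end{equation}

\emph{Step 4: intersections with the linking set.} Consider the compact set
\[
{\cal Z}=\set{(\tau,\mathbf y)\in[0,1]\times Y^k:\ \Phi(\Psi(\tau,\mathbf y))=0,\ \ \G(\Psi(\tau,\mathbf y))\le\eps}.
\]
Let $(\tau,\mathbf y)\in{\cal Z}$ and $u=\Psi(\tau,\mathbf y)$. Proposition \ref{P52} gives $\tau\ne1$ by \eqref{604}, and $\G(u)\le C\eps^p<\eps$ by \eqref{603}. It also shows that each of the $k$ additions raises $I_1$ by at least $c^*-O(\eps^p)$. So the entries of $\mathbf y$ are distinct, and by Lemma \ref{L53} each has $t=1+o(1)$.

We claim that no entry $y=(x,s,t)$ lies on $\partial Y$. Otherwise $u\ge\omega(y)$ by \eqref{602}. The function $\omega(y)^+$ is supported in a ball of radius $\rho_\eps=o(\ell)$, and its $p^*$-th power has mass $m_0+o(1)$. By \eqref{506} this ball meets some $B_{\ell/4}(z_i)$, so it lies in $Q_i$. In particular, $d(x)>1/\Lambda$. Since $\int_{Q_i}(u^+)^{p^*}=m_0$, the functions $(u^+)^{p^*}1_{Q_i}$ and $(tU_{x,s\mu_\eps})^{p^*}$ differ by $o(1)$ in $L^1$. Therefore
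\begin{equation} \label{605}
\Phi_i(u)=\Phi^0\Big(\frac{x-z_i}{\mu_i(u)},\frac{s\mu_\eps}{\mu_i(u)},t\Big)+o(1).
\end{equation}
As $\Phi_i(u)=0$, we get $s\mu_\eps/\mu_i(u)=s_0+o(1)$, and so $1/\Lambda<s<\Lambda$. Thus $y\notin\partial Y$, which proves the claim.

\emph{Step 5: the degree.} Let ${\cal M}$ be the manifold of unordered $k$-tuples of distinct interior points of $Y$. Its dimension is $k(N+2)$, which is also the dimension of the target of $\Phi$. By Step 4, ${\cal Z}$ projects to a compact subset of the open set $\set{\G\circ\Psi<\eps}$ in $[0,1]\times{\cal M}$. So the mod $2$ degree at $0$ of $\Phi\circ\Psi(\tau,\cdot)$ on $\set{\G\circ\Psi(\tau,\cdot)<\eps}$ is defined and independent of $\tau$. It is zero for $\tau=1$.

We compute it for $\tau=0$. Let $Y_i$ be the set of interior points $(x,s,t)$ of $Y$ with $|x-z_i|<\ell/8$. If $u=\Psi(0,\mathbf y)$ and $\Phi(u)=0$, then $u^+$ does not vanish identically in any of the $k$ balls $B_{\mu_i(u)}(z_i)$. By \eqref{602}, each $Y_i$ then contains an entry of $\mathbf y$. So all the zeros lie in $Y_1\times\dots\times Y_k$, which we regard as an open subset of ${\cal M}$.

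On this product, $u=u_0\vee\omega(y_i)$ in $Q_i$, and $u=u_0$ outside the balls $B_{\ell/4}(z_i)$. Hence $\G(u)<\eps$, the numbers $\mu_i(u)$ do not depend on $\mathbf y$, and $\Phi_i(u)$ depends only on $y_i$. Moreover, \eqref{605} holds uniformly in $y_i\in Y_i$. By the properties of $\Phi^0$ and the choice of $\Lambda$, each map $y_i\mapsto\Phi_i(u)$ has degree $\pm1$ on $Y_i$. So the mod $2$ degree for $\tau=0$ equals $1$. This contradiction proves the theorem. \qed

\subsection{Proofs of Corollaries \ref{C13}, \ref{C14}, and \ref{C16}}

Corollary \ref{C13} follows from Theorem \ref{T11} when $N<p^2+p$, and from \cite{CPY} when $N>p^2+p$. For Corollary \ref{C14} only the case $N=p^2+p$ remains. Then $N-1>p^2$, so \eqref{102} holds and \cite{DL} applies. Finally, if $u$ solves \eqref{101} with $\lambda/2$ in place of $\lambda$, then $(u,u)$ solves \eqref{104}. So Corollary \ref{C16} follows from Corollary \ref{C13}. \qed

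\end{document}
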